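\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\g}{{\bf{G}}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title[The landscape law for arbitrary potentials]
{The landscape law for elliptic operators with arbitrary nonnegative potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalue counting function $N(\lambda)$ of the Schr\"odinger operator
$-\Delta+V$, with $V\ge0$, on an open set $\Omega\subseteq\R^n$ is bounded above and below by
\[
\lambda^{n/2}\,\big|\{x\in\Omega:\ u(x)>c/\lambda\}\big|,
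\]
where $u$ is the landscape function, $-\Delta u+Vu=1$. All constants depend only on $n$, and the thresholds for $c$ are optimal in both bounds. It follows that the landscape law of David, Filoche and Mayboroda holds with no correction term and no doubling hypothesis.

The proof rests on an iterated inequality for Green potentials and a weak type inequality derived from it by duality. The same argument covers uniformly elliptic, fractional and lattice operators, and a variant covers the $p$-Laplacian.
\end{abstract}
\maketitle

\section{Introduction}\label{sect:intro}
Our starting point is the eigenvalue problem
\begin{equation}\label{eq:schr}
\begin{cases}
-\Delta f+Vf=\lambda f & \text{in}\;\;\Omega,\\
f=0 & \text{on}\;\;\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subseteq\R^n$, $n\ge1$, is any nonempty open set and $0\le V\in L^1_{loc}(\Omega)$.

Let $H$ be the self-adjoint operator associated with the form $\int(|\nabla f|^2+Vf^2)\,dx$ on $H^1_0(\Omega)\cap L^2(V dx)$. We write $\lambda_1$ for the bottom of its spectrum and $N(\lambda)\in[0,\infty]$ for the rank of its spectral projection on $[0,\lambda]$. When the spectrum is discrete, $N(\lambda)$ is the number of eigenvalues not exceeding $\lambda$.

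The \textit{landscape function} of Filoche and Mayboroda \cite{FM} is the Green potential of Lebesgue measure,
\begin{equation}\label{def:u}
u=\g1=\int_0^\infty e^{-tH}1\,dt .
\end{equation}
It is the minimal positive solution of $-\Delta u+Vu=1$, and it may be infinite. For $V=0$ it is the torsion function of $\Omega$.

Arnold, David, Jerison, Mayboroda and Filoche \cite{ADJMF} observed numerically that $N(\lambda)$ is well approximated by Weyl's formula with $1/u$ in place of $V$,
\[
N_W(\lambda)=(2\pi)^{-n}\,\big|\{(x,\xi)\in\Omega\times\R^n:\ |\xi|^2+1/u(x)<\lambda\}\big|,
\]
even where the usual Weyl formula fails.

A rigorous counterpart, the \textit{landscape law}, was obtained by David, Filoche and Mayboroda \cite{DFM} for bounded $V\ge0$ on a flat torus. Partition the space into congruent cubes with side between $\lambda^{-1/2}$ and $2\lambda^{-1/2}$. Let $N_u(\lambda)$ be the number of cubes $Q$ with $\esssup_Qu\ge1/\lambda$. It is proved in \cite{DFM} that, for small $\alpha>0$,
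\begin{equation}\label{DFM}
C_1\alpha^nN_u(C_2\alpha^{n+2}\lambda)-C_3N_u(C_2\alpha^{n+4}\lambda)\le N(\lambda)\le N_u(C_4\lambda).
\end{equation}
The negative term is removed there in two situations: when $u^2$ satisfies a doubling condition, and, in expectation, for Anderson type potentials. The constants then depend on the doubling constant or on the law of the potential.

Similar restrictions appear in the later work. Estimates of the form \eqref{DFM} were proved for tight binding models in \cite{AFMWZ} and for graphs in \cite{SWZ}. Bachmann, Froese and Schraven \cite{BFS1} replaced the count of cubes by the volume of a level set of $u$, assuming Kato and doubling conditions on $V$; see also \cite{BFS2}, and \cite{Po} for Shen's class of potentials. Eigenvalue bounds in terms of capacities or averages of $V$ are much older (see \cite{Fe, Maz}), but they do not involve $u$.

To the best of our knowledge, it has remained open whether the two-sided law holds for every $V\ge0$, with constants independent of $V$. We show that it does, and we determine the optimal thresholds.

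These thresholds come from the ground state. Set
\begin{equation}\label{def:Lambda}
\Lambda_n=\sup\lambda_1\|u\|_{L^\infty(\Omega)},
\end{equation}
the supremum being taken over all pairs $(\Omega,V)$ with $\lambda_1>0$. By a theorem of Vogt \cite{Vo} and the example of a ball,
$\max(1,\frac n8)\le\Lambda_n\le\frac n8+0.61\sqrt n+1$.

\begin{Thm}\label{thm:main}
Let $0<\varepsilon\le1$. There is a constant $C=C(n,\varepsilon)$ such that, for every open set $\Omega\subseteq\R^n$, every $0\le V\in L^1_{loc}(\Omega)$ and every $\lambda>0$,
\begin{equation}\label{main}
C^{-1}\lambda^{\frac n2}\Big|\Big\{u>\frac{\Lambda_n+\varepsilon}{\lambda}\Big\}\Big|
\le N(\lambda)\le
C\lambda^{\frac n2}\Big|\Big\{u>\frac{1}{(1+\varepsilon)\lambda}\Big\}\Big|.
\end{equation}

No constant $C$ works if $\Lambda_n+\varepsilon$ is replaced by a number less than $\Lambda_n$, or if $1+\varepsilon$ is replaced by a number less than $1$.
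\end{Thm}

The lower bound is the main point. It also holds for the larger quantity $N_u$, and this removes the negative term from \eqref{DFM}.

\begin{Cor}\label{cor:box}
Let $\Omega$ be an open subset of $\R^n$ or of the torus $\R^n/L\Z^n$ (possibly the whole space), and let $0\le V\in L^1_{loc}(\Omega)$. There is a constant $C=C(n)$ such that
\begin{gather*}
N_u(\lambda)\le N(C\lambda),\qquad N(\lambda)\le N_u(C\lambda),\\
N_W(\lambda)\le N(C\lambda),\qquad N(\lambda)\le N_W(C\lambda).
\end{gather*}
Here $\lambda>0$ in the case of $\R^n$, and $\lambda\ge L^{-2}$ in the case of the torus.
\end{Cor}

Since the constants do not depend on $V$, they survive averaging. Let $V\ge0$ be a random locally integrable potential on $\R^n$ whose law is invariant under $\Z^n$. Its integrated density of states is
$k(\lambda)=\lim_{L\to\infty}L^{-n}\,\mathbb E\,N_{(0,L)^n}(\lambda)$; the limit exists by superadditivity. With $u$ the landscape function on $\R^n$, put
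$\varrho(t)=\mathbb E\,|\{x\in(0,1)^n:u(x)>t\}|$.

\begin{Cor}\label{cor:random}
For every such potential, and with the constant $C$ of Theorem \ref{thm:main},
\[
C^{-1}\lambda^{\frac n2}\varrho\Big(\frac{\Lambda_n+\varepsilon}{\lambda}\Big)\le k(\lambda)\le
C\lambda^{\frac n2}\varrho\Big(\frac1{(1+\varepsilon)\lambda}\Big),\qquad\lambda>0 .
\]
\end{Cor}

No independence, mixing or boundedness of $V$ is required here.

\begin{Rem}\label{rem:Lr}
Integration of \eqref{main} against $\lambda^{-r-n/2-1}d\lambda$ gives
$\operatorname{Tr}H^{-r-n/2}\approx\int_\Omega u^r\,dx$ for all $r>0$, with constants depending only on $n$ and $r$.
\end{Rem}

Our method resembles that of Seesanea and Verbitsky \cite[Lemmas 4.1 and 4.2]{SV}, who estimate Green potentials in $L^r$ in three steps. They apply an iterated inequality of Grigor'yan and Verbitsky \cite{GV} to a power of a potential. They then move the Green operator onto the other factor by Fubini's theorem, which gives a two weight inequality. Finally they absorb the unknown quantity, after a truncation has made it finite.

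A power mixes all the levels of $u$, whereas \eqref{main} concerns a single level. Our argument has three similar steps, with the function $\min(\cdot,s)$ in place of a power, and we apply them to the shifted landscape $u_\mu=(H+\mu)^{-1}1$, which was also used in \cite{BFS2}. The outcome is Lemma \ref{lem:weak}: a level set of $u$ is not much larger in measure than a slightly lower level set of $u_\mu$. As $u_\mu\le1/\mu$, the function $u_\mu$ can be localized near its high values without any doubling hypothesis.

This comparison uses no geometry, so it applies to other operators. Let $(X,d)$ be a separable metric space with a $\sigma$-finite Borel measure $m$. Let $H\ge0$ be self-adjoint on $L^2(X,m)$, and suppose that $T_t=e^{-tH}$ has a symmetric kernel $p_t(x,y)\ge0$ with $T_t1\le1$. Define $N$ and $u$ as before.

\begin{Thm}\label{thm:general}
Let $t,r,\Phi>0$ and $A\ge1$. Suppose that $m(B(x,6r))\le A/\Phi$ for all $x\in X$, and that almost everywhere
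\begin{equation}\label{cond:kernel}
p_t(x,y)\le\Phi,\qquad\int_{\{y:\,d(x,y)\ge r\}}p_t(x,y)\,dm(y)\le\frac14 .
\end{equation}
Then
\[
N\Big(\frac1t\Big)\le90\,\Phi\,m(\{u>t/2\}),\qquad
N\Big(\frac{\log(32A)}{t}\Big)\ge\frac{\Phi}{64A^2}\,m(\{u>24t\}).
\]
\end{Thm}

\begin{Rem}\label{rem:examples}
Only upper bounds on the kernel are assumed, so the hypotheses persist when a potential $V\ge0$ or a Dirichlet condition is added. By the standard heat kernel estimates they hold for all $t>0$, with $A$ independent of $t$ and a suitable constant $K$, in the following cases:
\begin{itemize}
\item[(i)] uniformly elliptic operators $-\operatorname{div}(\mathcal A\nabla\cdot)$ with bounded measurable symmetric coefficients, where $r=Kt^{1/2}$, $\Phi=Kt^{-n/2}$;
\item[(ii)] the fractional Laplacian $(-\Delta)^\alpha$, $0<\alpha<1$, where $r=Kt^{1/(2\alpha)}$, $\Phi=Kt^{-n/(2\alpha)}$;
\item[(iii)] the Laplacian on $\Z^n$, where $r=K(1+t)^{1/2}$, $\Phi=K(1+t)^{-n/2}$.
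\end{itemize}
\end{Rem}

Our last result concerns the quasilinear problem
\begin{equation}\label{eq:p}
\begin{cases}
-\Delta_pf+V|f|^{p-2}f=\lambda|f|^{p-2}f & \text{in}\;\;\Omega,\\
f=0 & \text{on}\;\;\partial\Omega,
\end{cases}
\end{equation}
where $1<p<\infty$, $\Omega$ is bounded and $0\le V\in L^\infty(\Omega)$. Let $N_p(\lambda)$ be the number of its variational eigenvalues not exceeding $\lambda$ (see Sec.~\ref{sect:quasi}). Let $u\in W^{1,p}_0(\Omega)$ solve $-\Delta_pu+Vu^{p-1}=1$.

\begin{Thm}\label{thm:p}
There is a constant $C=C(n,p)$ such that, for all $\lambda>0$,
\[
C^{-1}\lambda^{\frac np}\,\big|\{u^{p-1}>C/\lambda\}\big|\le N_p(\lambda)\le
C\lambda^{\frac np}\,\big|\{u^{p-1}>1/(C\lambda)\}\big| .
\]
\end{Thm}

For $V=0$, the corresponding comparison between the first eigenvalue and $\|u\|_\infty^{1-p}$ is due to van den Berg and Bucur \cite{BB}.

We do not compute $\Lambda_n$, and we make no attempt to optimize the multiplicative constants.

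Sec.~2 collects the known facts that we use. Sec.~3 contains the iterated and weak type inequalities, followed by the proofs of all the linear results. Theorem \ref{thm:p} is proved in Sec.~4.

\section{Preliminaries}
\subsection{Semigroups and Green operators}\label{sect:semi}
Let $X$, $m$ and $H$ be as described before Theorem \ref{thm:general}. Functions are real-valued, and inequalities between them hold almost everywhere. The operators $T_t$ and $\g_\mu=(H+\mu)^{-1}$, $\mu>0$, extend to nonnegative measurable functions by monotone convergence. We put $\g=\sup_{\mu>0}\g_\mu$ and
\[
u_\mu=\g_\mu1=\int_0^\infty e^{-\mu t}\,T_t1\,dt,\qquad 0\le u_\mu\le\min(u,1/\mu).
\]
All these operators are symmetric; in particular $\int h\,\g f\,dm=\int f\,\g h\,dm$ for $f,h\ge0$. For $\alpha>\mu>0$, the resolvent identity gives
\begin{equation}\label{resolvent}
\g_\mu=\g_\alpha+(\alpha-\mu)\g_\alpha\g_\mu,\qquad
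\g=\frac1\alpha\sum_{k\ge1}(\alpha\g_\alpha)^k .
\end{equation}
We also use the identity $\|T_{t/2}\|^2_{L^2\to L^\infty}=\|T_t\|_{L^1\to L^\infty}$; see \cite{Da}.

\subsection{Schr\"odinger operators}\label{sect:schr}
Let $Z_t$ be Brownian motion with generator $\Delta$, and let $\tau_D$ be its exit time from an open set $D$. For problem \eqref{eq:schr}, in $\R^n$ or on a torus, the Feynman--Kac formula \cite{Si} shows that $p_t$ is dominated by the free heat kernel. It also gives the representative
\begin{equation}\label{FK}
u_\mu(x)=\mathbb E_x\int_0^{\tau_\Omega}\exp\Big(-\mu t-\int_0^tV(Z_\theta)\,d\theta\Big)\,dt,
\qquad\mu\ge0,
\end{equation}
where $u_0=u$. We set $u_\mu=0$ outside $\Omega$, and write $u^D$ for the landscape function of $(\Omega\cap D,V)$. By \eqref{FK}, $u^D$ increases to $u$ as $D$ exhausts the space.

Let $Q\subset\R^n$ be a cube of side $\ell$, and let $3Q$ be the concentric open cube of side $3\ell$. To leave $3Q$ from a point of $Q$, some coordinate of $Z_t$ must move by $\ell$ in one of two directions. The Laplace transform of each of these $2n$ hitting times is $e^{-\sqrt\mu\,\ell}$. Splitting the integral in \eqref{FK} at $\tau_{3Q}$, we get
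\begin{equation}\label{localize}
u_\mu\le u^{3Q}+2n\mu^{-1}e^{-\sqrt\mu\,\ell}\qquad\text{on}\;\;Q .
\end{equation}
The strong Markov property at the exit time from a ball bounds $u(x)$ by a spherical mean of $u$ plus the mean exit time. Averaging over the radius yields
\begin{equation}\label{mean}
u(x)\le\frac1{|B(x,\rho)|}\int_{B(x,\rho)}u\,dy+\frac{\rho^2}{2n}
\end{equation}
for all $x$ and $\rho>0$, with $\rho\le L/2$ on the torus.

\begin{Thm}[\cite{Vo}]\label{thm:vogt}
For problem \eqref{eq:schr} in $\R^n$ with $\lambda_1>0$,
\[
1\le\lambda_1\|u\|_{L^\infty(\Omega)}\le\frac n8+0.61\sqrt n+1 .
\]
\end{Thm}

Our proofs need only that $1\le\Lambda_n<\infty$. This also follows from the example $V\equiv1$ on $\R^n$ and Theorem \ref{thm:general}.

\subsection{Quasilinear equations}\label{sect:quasi}
In the setting of \eqref{eq:p}, functions in $W^{1,p}_0(\Omega)$ are extended by zero. We write
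\[
\mathcal Lf=-\Delta_pf+V|f|^{p-2}f,\qquad\E(f)=\int_\Omega(|\nabla f|^p+V|f|^p)\,dx .
\]
The variational eigenvalues are $\lambda_k=\inf_S\max_{f\in S}\E(f)$. Here $S$ ranges over the compact symmetric subsets of $\{f\in W_0^{1,p}(\Omega):\|f\|_{L^p}=1\}$ of genus at least $k$. The genus of $S$ is the least $j$ for which there is an odd continuous map $S\to\R^j\setminus\{0\}$. A sphere in a $k$-dimensional subspace has genus $k$.

Test the equation $\mathcal Lu=1$ with $|f|^p(u+\delta)^{1-p}$, where $f\in C_0^\infty(\Omega)$, and apply Picone's inequality \cite{AH}. This gives $\int|f|^p(u+\delta)^{1-p}dx\le\E(f)$. Letting $\delta\to0$ and using density, we obtain
\begin{equation}\label{picone}
\int_{\{u^{p-1}\le a\}}|f|^p\,dx\le a\,\E(f),\qquad f\in W_0^{1,p}(\Omega),\quad a>0 .
\end{equation}

We shall also need the local boundedness of subsolutions.

\begin{Thm}[{\cite[Chapter 3]{MZ}}]\label{thm:localmax}
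Let $Q$ be a cube of side $\ell$, and let $v\ge0$ be a weak solution of $-\Delta_pv\le1$ in $3Q$. Then, with $C=C(n,p)$,
\[
\esssup_Qv\le C\Big(\ell^{-n}\int_{2Q}v^p\,dx\Big)^{1/p}+C\ell^{\frac p{p-1}} .
\]
\end{Thm}

\section{Eigenvalue bounds for linear operators}
The four lemmas of this section hold in the general setting of Sec.~\ref{sect:semi}.

The first one is an iterated inequality. In \cite{GV} and \cite[Theorem 2.7]{SV} it appears as $\gamma\,\g((\g\sigma)^{\gamma-1}d\sigma)\le(\g\sigma)^\gamma$, $0<\gamma\le1$, for kernels obeying the maximum principle. We need it for a different concave function and for $u_\mu$, so we give a proof.

\begin{Lem}\label{lem:iterated}
Let $\mu,s>0$. Then
\begin{equation}\label{iterated}
\g\big((1-\mu u_\mu)\,1_{\{u_\mu\le s\}}\big)\le\min(u_\mu,s).
\end{equation}
\end{Lem}

\begin{proof}
Put $v=u_\mu$, $w=\min(v,s)$ and $h=1-\mu v\ge0$. For $\alpha>\mu$ let $P=\alpha\g_\alpha$, so that $P1\le1$. By \eqref{resolvent}, $v-Pv=\alpha^{-1}Ph$.

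On $\{v\le s\}$ we have $w-Pw\ge v-Pv$, and on $\{v>s\}$ we have $w-Pw\ge s-P(s)\ge0$. Hence
\[
w-Pw\ge\alpha^{-1}\,1_{\{v\le s\}}\,Ph .
\]
Apply $P^k$ and sum over $k\ge1$. The left-hand side telescopes, and \eqref{resolvent} gives
\[
\g\big(1_{\{v\le s\}}\,Ph\big)\le Pw\le w .
\]

Choose functions $0\le h_i\in L^2$ increasing to $h$. Since $\alpha\g_\alpha h_i\to h_i$ in $L^2$ as $\alpha\to\infty$, a diagonal argument provides $\alpha_j\to\infty$ with $\liminf_j\alpha_j\g_{\alpha_j}h\ge h$. Fatou's lemma now yields \eqref{iterated}.
\end{proof}

Duality turns \eqref{iterated} into a weak type inequality, akin to Hopf's maximal lemma in ergodic theory. This is the step that replaces the doubling hypothesis.

\begin{Lem}\label{lem:weak}
Let $\mu,s>0$ with $\mu s<1$. Put $s_*=s/(1-\mu s)$ and $W=\{u_\mu>s\}$. Then
\begin{equation}\label{weak1}
\int_{X\setminus W}(u-s_*)_+\,dm\le s_*\,m(W).
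\end{equation}
Consequently,
\begin{equation}\label{weak2}
m(\{u>t\})\le\frac{t}{t-s_*}\,m(W),\qquad t>s_* .
\end{equation}
\end{Lem}

\begin{proof}
Outside $W$ we have $1-\mu u_\mu\ge1-\mu s$. Thus Lemma \ref{lem:iterated} shows that $\g1_{X\setminus W}\le s_*$ on all of $X$.

Let $E\subset X\setminus W$ have finite measure. Then $\g1_E\le s_*$ as well, and by symmetry
\[
\int_Eu\,dm=\int_E\g1_{X\setminus W}\,dm+\int_W\g1_E\,dm\le s_*\,m(E)+s_*\,m(W).
\]
As $m(E)<\infty$, the first term on the right can be moved to the left. Letting $E$ increase to $\{u>s_*\}\setminus W$ gives \eqref{weak1}.

By Chebyshev's inequality, $m(\{u>t\}\setminus W)\le s_*m(W)/(t-s_*)$. Adding $m(W)$ gives \eqref{weak2}.
\end{proof}

The next lemma gives the upper bounds. It is a version of the known principle that low energy states concentrate where $u$ is large; compare \cite{DFM, BFS1}.

\begin{Lem}\label{lem:upper}
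Let $\lambda>0$ and $0<\varepsilon\le1$. If $p_{1/\lambda}\le\Phi$, then
\[
N(\lambda)\le\frac{12e^2}{\varepsilon^2}\,\Phi\,m\Big(\Big\{u>\frac1{(1+\varepsilon)\lambda}\Big\}\Big).
\]
\end{Lem}

\begin{proof}
Put $\mu=\varepsilon\lambda/2$, $a=((1+\varepsilon)\lambda)^{-1}$ and $E=\{u>a\}$. Let $\Pi$ be the spectral projection of $H$ on $[0,\lambda]$.

From $2f(x)f(y)\le f(x)^2+f(y)^2$ we get $\langle f,T_tf\rangle\le\int f^2\,T_t1\,dm$. Hence, for $f$ in the range of $\Pi$,
\[
\frac{\|f\|^2}{\lambda+\mu}\le\langle f,\g_\mu f\rangle\le\int f^2u_\mu\,dm
\le a\|f\|^2+\frac1\mu\int_Ef^2\,dm .
\]
Since $\mu((\lambda+\mu)^{-1}-a)\ge\varepsilon^2/12$, it follows that $\|f\|^2\le12\varepsilon^{-2}\|1_Ef\|^2$. Summing over an orthonormal basis of the range, we find
\[
N(\lambda)\le12\varepsilon^{-2}\|1_E\Pi\|_{HS}^2,
\]
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. Finally, $\Pi=T_{1/\lambda}\,e^{H/\lambda}\Pi$ and $\|e^{H/\lambda}\Pi\|\le e$. Therefore
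\[
\|1_E\Pi\|_{HS}^2\le e^2\int_E\int_Xp_{1/\lambda}(x,y)^2\,dm(y)\,dm(x)\le e^2\,\Phi\,m(E).\qedhere
\]
\end{proof}

The last lemma produces low eigenvalues from sets near which the semigroup retains a fixed amount of mass. It does not require $H$ to be local.

\begin{Lem}\label{lem:count}
Suppose that $p_t\le\Phi$ and $A\ge1$. Let $B_1,\dots,B_k$ be disjoint measurable sets with $m(B_i)\le A/\Phi$ and $\|T_t1_{B_i}\|_{L^\infty}\ge\frac14$. Then
\[
N\big(t^{-1}\log(32A)\big)\ge\frac{k}{32A}.
\]
\end{Lem}

\begin{proof}
We have
\[
\tfrac1{16}\le\|T_{t/2}\|^2_{L^2\to L^\infty}\|T_{t/2}1_{B_i}\|^2\le\Phi\,\langle1_{B_i},T_t1_{B_i}\rangle .
\]
The functions $f_i=m(B_i)^{-1/2}1_{B_i}$ are orthonormal. The matrix $(\langle f_i,T_tf_j\rangle)$ thus has its eigenvalues in $[0,1]$ and has trace at least $k/(16A)$. So at least $k/(32A)$ of its eigenvalues are greater than or equal to $1/(32A)$.

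On the span of the corresponding eigenvectors, $\langle f,T_tf\rangle\ge\|f\|^2/(32A)$. No nonzero such $f$ is orthogonal to the spectral subspace of $H$ for $[0,t^{-1}\log(32A)]$. The lemma follows.
\end{proof}

We turn to the proofs of the linear results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is Lemma \ref{lem:upper} with $\Phi=(\lambda/4\pi)^{n/2}$.

For the lower bound, put
\[
t=\frac{\Lambda_n+\varepsilon}{\lambda},\qquad\delta=\frac{\varepsilon}{3(\Lambda_n+\varepsilon)}\le\frac16,\qquad
\mu=\frac\delta t,\qquad s=(1-2\delta)t .
\]
Then $s_*\le(1-2\delta)t/(1-\delta)\le(1-\delta)t$. With $W=\{u_\mu>s\}$, inequality \eqref{weak2} gives
\begin{equation}\label{step1}
|\{u>t\}|\le\delta^{-1}|W| .
\end{equation}

Partition $\R^n$ into a grid of cubes of side $\ell=\mu^{-1/2}\log(2n/\delta^2)$. For this choice, the last term in \eqref{localize} equals $\delta t$. If a cube $Q$ meets $W$ in positive measure, then \eqref{localize} implies
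\[
\|u^{3Q}\|_{L^\infty}>(1-3\delta)t=\Lambda_n/\lambda .
\]
By \eqref{def:Lambda}, the first eigenvalue of $(\Omega\cap3Q,V)$ is less than $\lambda$.

The grid splits into $3^n$ classes, in each of which the cubes $3Q$ are disjoint. Eigenfunctions belonging to disjoint cubes are orthogonal both in $L^2$ and for the form of $H$. By the min-max principle, each class contains at most $N(\lambda)$ cubes that meet $W$ in positive measure. Thus $|W|\le(3\ell)^nN(\lambda)$. Since $\ell=C(n,\varepsilon)\lambda^{-1/2}$, this and \eqref{step1} prove the lower bound.

It remains to check optimality. If $\Lambda<\Lambda_n$, there is a pair $(\Omega,V)$ and a number $\lambda<\lambda_1$ with $\lambda\|u\|_{L^\infty}>\Lambda$. Then $N(\lambda)=0$, although $|\{u>\Lambda/\lambda\}|>0$. If $0<\theta<1$, take $\Omega=\R^n$ and $V\equiv1$, so that $u\equiv1$. For $1<\lambda<1/\theta$ we have $N(\lambda)=\infty$, although $\{u>1/(\theta\lambda)\}$ is empty.
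\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The first inequality is Lemma \ref{lem:upper} with $\varepsilon=1$.

For the second, take $\mu=1/(4t)$ and $s=3t$, so that $s_*=12t$, and let $W=\{u_\mu>s\}$. Since $T_\theta1$ decreases in $\theta$, we have $u_\mu\le t+4t\,T_t1$. Hence $T_t1>\frac12$ on $W$. In view of \eqref{cond:kernel},
\begin{equation}\label{retain}
\|T_t1_B\|_{L^\infty}\ge\tfrac14
\end{equation}
whenever $B$ contains the $r$-neighborhood of a subset of $W$ of positive measure.

Write $N_*=N(t^{-1}\log(32A))$; we may assume that it is finite. Consider points $x_i$ in the support of $m|_W$ with mutual distances at least $6r$. The balls $B(x_i,3r)$ are disjoint and satisfy \eqref{retain}. By Lemma \ref{lem:count}, there are at most $32AN_*$ such points. For a maximal family, the balls $B(x_i,6r)$ cover the support of $m|_W$. Therefore
\begin{equation}\label{volW}
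\Phi\,m(W)\le32A^2N_* .
\end{equation}
By \eqref{weak2}, $m(\{u>24t\})\le2m(W)$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:box}]
All constants in this proof depend only on $n$. Let $F(\lambda)=\lambda^{n/2}|\{u>1/\lambda\}|$. We write $f\preceq g$ if, for some $C\ge1$, we have $f(\lambda)\le Cg(C\lambda)$ for all $\lambda$ in the stated range.

Theorem \ref{thm:general} applies with $X=\Omega$, $r=Ct^{1/2}$ and $\Phi=Ct^{-n/2}$, provided $t\le L^2$ on the torus. It gives $N\preceq F\preceq N$. Directly from the definitions, $F\preceq N_W\preceq F$ and $F\preceq N_u$. We claim that
\begin{equation}\label{boxes}
N_u\preceq N .
\end{equation}

Take $t=1/(48\lambda)$, and let $W$ be as in the preceding proof, so that $s_*=1/(4\lambda)$. In each cube $Q$ counted by $N_u(\lambda)$, choose a point $x_Q$ with $u(x_Q)>7/(8\lambda)$. Let $B_Q=B(x_Q,\frac12\lambda^{-1/2})$. By \eqref{mean},
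\[
\int_{B_Q}(u-s_*)_+\,dx\ge\frac{|B_Q|}{2\lambda}.
\]

Consider first the cubes with $|B_Q\cap W|=0$. The balls $B_Q$ have bounded overlap, so \eqref{weak1} shows that there are at most $C\lambda^{n/2}|W|$ such cubes. By \eqref{volW}, this is at most $CN(C\lambda)$.

For each remaining cube, the $r$-neighborhood of $B_Q$ in $\Omega$ satisfies \eqref{retain} and has measure at most $C/\Phi$. Each of these neighborhoods meets at most $C$ others, so a fixed proportion of them are pairwise disjoint. By Lemma \ref{lem:count}, there are at most $CN(C\lambda)$ such cubes. This proves \eqref{boxes}.

Thus $f\preceq F\preceq f$ for each of $f=N$, $N_u$, $N_W$. To remove the constant factors, note that $F(\lambda)\le K^{-n/2}F(K\lambda)$ for $K\ge1$. If $f$ and $g$ are two of these three functions, then
\[
f(\lambda)\le CF(C\lambda)\le CK^{-n/2}F(CK\lambda)\le C^2K^{-n/2}g(C^2K\lambda).
\]
It suffices to choose $K=C^{4/n}$.
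\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
Let $D_L=(0,L)^n$, where $L$ is an integer. We apply Theorem \ref{thm:main} in $D_L$ and take expectations. It is then enough to show that, for every $t>0$,
\[
\lim_{L\to\infty}L^{-n}\,\mathbb E\,|\{u^{D_L}>t\}|=\varrho(t).
\]
Since $u^{D_L}\le u$, each term is at most $\varrho(t)$. Conversely, fix $R$. On every unit cube $j+(0,1)^n$ with $j+(-R,R)^n\subset D_L$, we have $u^{D_L}\ge u^{j+(-R,R)^n}$. By stationarity, the lower limit is at least
\[
\mathbb E\,|\{x\in(0,1)^n:u^{(-R,R)^n}(x)>t\}|,
\]
and this increases to $\varrho(t)$ as $R\to\infty$.
\end{proof}

\section{Eigenvalue bounds for problem \eqref{eq:p}}
For $p\ne2$ there is no symmetric kernel, and the monotonicity of $\mathcal L$ takes the place of Fubini's theorem. Replacing $\Omega$ by $\mu^{1/p}\Omega$ and $V$ by $\mu^{-1}V(\mu^{-1/p}\,\cdot)$ divides the eigenvalues by $\mu$ and multiplies $u^{p-1}$ by $\mu$. We may therefore work at unit scale.

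Let $v\in W_0^{1,p}(\Omega)$ be the solution of
\begin{equation}\label{eq:shifted}
\mathcal Lv+|v|^{p-2}v=1 .
\end{equation}
Testing with $v_-$ and $(v-1)_+$ shows that $0\le v\le1$. Put $s=2^{-1/(p-1)}$ and $W=\{v>s\}$. The following lemma corresponds to Lemmas \ref{lem:iterated} and \ref{lem:weak}.

\begin{Lem}\label{lem:weak-p}
We have $|\{u^{p-1}>2\}|\le2|W|$.
\end{Lem}

\begin{proof}
Let $0\le\varphi\in W_0^{1,p}(\Omega)\cap L^\infty(\Omega)$. Let $h_\delta$ equal $1$ on $[0,s]$, vanish on $[s+\delta,\infty)$, and be linear in between. Test \eqref{eq:shifted} with $\varphi\,h_\delta(v)$. The term $\int\varphi\,h_\delta'(v)|\nabla v|^p\,dx$ is nonpositive. Discarding it and letting $\delta\to0$, we obtain the iterated inequality
\[
\langle\mathcal L\min(v,s),\varphi\rangle\ge\int_{\{v\le s\}}(1-v^{p-1})\,\varphi\,dx\ge\frac12\int_{\Omega\setminus W}\varphi\,dx .
\]
Hence the function $w=4^{1/(p-1)}\min(v,s)$ satisfies $\mathcal Lw\ge2\cdot1_{\Omega\setminus W}$ and $w^{p-1}\le2$.

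Now take $\varphi=\min((u-w)_+/\delta,1)$. By monotonicity,
\[
0\le\langle\mathcal Lu-\mathcal Lw,\varphi\rangle\le\int_\Omega\varphi\,dx-2\int_{\Omega\setminus W}\varphi\,dx .
\]
Letting $\delta\to0$, we find that $E=\{u>w\}$ satisfies $2|E\setminus W|\le|E|$. Thus $|E|\le\frac12|E|+|W|$. Since $|E|<\infty$, this gives $|E|\le2|W|$. The set $E$ contains $\{u^{p-1}>2\}$, so the lemma follows.
\end{proof}

The second lemma shows that every point of $W$ lies near a test function of bounded energy. This is where the bound $v\le1$ is used.

\begin{Lem}\label{lem:local-p}
There are constants $\ell,C_0>0$, depending only on $n$ and $p$, with the following property. If a cube $Q$ of side $\ell$ meets $W$ in positive measure, then some nonzero $f\in W_0^{1,p}(\Omega)$ supported in $3Q$ satisfies $\E(f)\le C_0\|f\|_{L^p}^p$.
\end{Lem}

\begin{proof}
Test \eqref{eq:shifted} with $\varphi\min(v/\delta,1)$, where $0\le\varphi\in C_0^\infty(\R^n)$, and let $\delta\to0$. This shows that the zero extension of $v$ satisfies $-\Delta_pv\le1$ in $\R^n$. Choose $\ell$ so that the last term in Theorem \ref{thm:localmax} is at most $s/2$. As $\esssup_Qv>s$, we get $\int_{2Q}v^p\,dx\ge c(n,p)>0$.

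Let $\zeta\in C_0^\infty(3Q)$ equal $1$ on $2Q$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le C/\ell$. Test \eqref{eq:shifted} with $\zeta^pv$. Young's inequality and the bound $v\le1$ give
\[
\E(\zeta v)\le C\int_{3Q}\big(|\nabla\zeta|^pv^p+v\big)\,dx\le C(n,p).
\]
The function $f=\zeta v$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
Take a grid of cubes with the side $\ell$ of Lemma \ref{lem:local-p}. Among the cubes that meet $W$ in positive measure, we can select $k\ge(3\ell)^{-n}|W|$ whose triples are disjoint. The corresponding functions $f$ have disjoint supports, so $\E\le C_0$ on the $L^p$ unit sphere of their span. This sphere has genus $k$. By Lemma \ref{lem:weak-p},
\[
N_p(C_0)\ge k\ge\tfrac12(3\ell)^{-n}\,|\{u^{p-1}>2\}| .
\]
The lower bound follows by scaling.

For the upper bound, let $a,\rho>0$ be small and put $E=\{u^{p-1}>a\}$. Take a grid of side $\rho$, and let $Q_1,\dots,Q_M$ be its cubes with $|Q\cap E|\ge\frac12|Q|$. Then $M\le2\rho^{-n}|E|$.

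Suppose that $f\in W_0^{1,p}(\Omega)$ has mean zero on each $Q_i$. By Poincar\'e's inequality, every cube $Q$ of the grid satisfies
\[
\int_Q|f|^p\,dx\le C\rho^p\int_Q|\nabla f|^p\,dx+C\int_{Q\setminus E}|f|^p\,dx .
\]
Indeed, on the cubes $Q_i$ we use the vanishing mean, and on the other cubes the inequality $|Q\setminus E|>\frac12|Q|$. Summing over the grid and using \eqref{picone}, we get $\|f\|_{L^p}^p\le C(\rho^p+a)\,\E(f)$. Fix $a$ and $\rho$, depending only on $n$ and $p$, so that $C(\rho^p+a)\le\frac12$.

Now let $S$ be a compact symmetric subset of the $L^p$ unit sphere with $\max_S\E<2$. By what we have just shown, the odd continuous map $f\mapsto(\int_{Q_i}f\,dx)_{i=1}^M$ does not vanish on $S$. So the genus of $S$ is at most $M$. Hence $\lambda_{M+1}\ge2$, and
\[
N_p(1)\le M\le2\rho^{-n}\,|\{u^{p-1}>a\}| .
\]
Scaling gives the upper bound for every $\lambda>0$.
\end{proof}

\end{document}
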